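\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\supp}{supp}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
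\numberwithin{equation}{section}

\begin{document}

\title[Multi-frequency localization at a fixed frequency]
{On localization for multi-frequency quasi-periodic operators with a fixed frequency vector}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Schr\"odinger operators on $\Z$ whose potential is an analytic function on $\T^d$ sampled along a shift. For every non-constant potential and every Diophantine frequency vector we prove, at large coupling, Anderson localization for almost every phase and dynamical localization in expectation. We also sharpen the finite volume theorem of Goldstein, Schlag and Voda, reducing the localization window on $[1,N]$ from $\exp((\log N)^\eps)$ to $(\log N)^C$. For almost every frequency this requires only a positive Lyapunov exponent. At large coupling it holds for every Diophantine frequency, for all but $(\log N)^C$ of the eigenfunctions.
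\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The study of localization for potentials with several frequencies goes back to Chulaevsky and Sinai \cite{CS}. For general analytic potentials with positive Lyapunov exponent, localization was proved by Bourgain and Goldstein \cite{BG} on $\T^2$ and by Bourgain \cite{Bou05} on $\T^d$. See \cite{Bou07,JLS} for lattices of higher dimension. Goldstein, Schlag and Voda \cite{GSV1} obtained the finite volume counterpart. They showed that the eigenfunctions on $[1,N]$ are localized in windows of length $\exp((\log N)^{\eps})$, and that the eigenvalue spacings are at least exponentially small in that length. All these theorems discard a set of frequency vectors which depends on the potential and has no arithmetic description.

\smallskip

When the phase is one-dimensional, the frequency can often be kept fixed. For the almost Mathieu operator this is the theorem of Jitomirskaya \cite{Jit}. For a general analytic potential at large coupling and any Diophantine frequency, Eliasson \cite{Eli} proved that the spectrum is pure point for almost every phase. Exponential decay was established recently by Cao, Shi and Zhang \cite{CSZ}, and by dynamical methods in \cite{WYZ,LWYZ}. Han, Schlag and Yang \cite{HSY} prove Cantor spectrum at a fixed frequency by finite volume methods. The arguments of \cite{CSZ,HSY} use that on $\T$ a given energy produces a bounded number of resonant regions. This fails on $\T^d$.

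\smallskip

For $d\ge2$ the closest result at a fixed frequency is \cite{GSV2}, where the spectrum is shown to be an interval for a class of large potentials. To our knowledge, localization for almost every phase was not known for general analytic potentials and a prescribed Diophantine vector, at any coupling. We prove it here at large coupling. We also bring the window of \cite{GSV1} down to a power of $\log N$, under the hypotheses of that paper.

\smallskip

Let $V:\T^d\to\R$ be analytic, $\T=\R/\Z$, and
\begin{equation}\label{eq:H}
[H(x)\psi](n)=-\psi(n+1)-\psi(n-1)+\lambda V(x+n\omega)\psi(n).
\end{equation}
We write $|\cdot|$ for the Euclidean norm of a point and $\|\cdot\|$ for its distance to the integer lattice. Norms of sequences are $\ell^2$ norms. Given $a>0$ and $b>d$, let $\T^d(a,b)$ be the set of $\omega$ with
\begin{equation}\label{eq:DC}
\|k\cdot\omega\|\ge a|k|^{-b},\qquad k\in\Z^d\setminus\{0\}.
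\end{equation}
For an interval $J\subset\Z$ let $H_J(x)$ be the Dirichlet restriction of $H(x)$, and let $f_J(x,E)=\det(H_J(x)-E)$, $f_\emptyset=1$. The Lyapunov exponent is $L(E)$, and $S=\log(3+\lambda\|V\|_\infty)$.

\smallskip

The obstacle to localization is a {\em double resonance}: boxes at the phases $x$ and $x+t$, $t=n\omega$, have almost the same eigenvalue. The set of such $x$ is essentially semialgebraic. So either it has very small measure, or it contains a ball, on which one eigenvalue graph is nearly a translate of another. Containing a ball is again a semialgebraic condition on $(t,\omega)$. We apply the method of steep planes \cite{BG,Bou05} to this condition, rather than to the resonance at one phase. This already gives the polylogarithmic window.

\smallskip

At a fixed frequency such balls have to be ruled out. The usual tool is the resultant of two local characteristic polynomials. If a box of length $N$ has $K$ eigenvalues near the given energy, the resultant has $K^2$ factors, while the eigenvalues are only accurate to $e^{-cN}$. For $d\ge2$ the general bound is $K\le N^{1-\delta}$, which is too weak. In \cite{GSV1} it is improved by removing frequencies as in \cite{Bou07}.

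We use two other devices. First, for most phases there is a scale $N$ with at most $N^\eps$ resonant sites, for {\em every} Diophantine $\omega$ (Section~\ref{sec:sparse}). Second, we replace the resultant by potential theory on the curve $f_J=0$. This carries a resonance from a tiny set to a much larger ball. The loss depends on the number of resonant sites where one starts, and not on the number of eigenvalue branches met along the way (Section~\ref{sec:prop}). By induction on scales, a persistent resonance then produces an approximate period of $V$. As in \cite{Eli,GSV2}, the induction treats all shifts $t$, not only multiples of $\omega$.

\medskip

In the statements below $(E_j,\psi_j)$, $1\le j\le N$, are the eigenpairs of $H_{[1,N]}(x)$, with $\|\psi_j\|=1$.

\begin{mainthm}\label{thm:A}
Let $\lambda=1$ and $\gamma>0$. There are $C_0,c_0>0$, depending only on $d,a,b$, and a decreasing family of sets $\Omega(R)\subset\T^d$ such that the following holds for $N\ge N_0(V,a,b,\gamma)$ and $(\log N)^{C_0}\le R\le N$. We have $\mes\Omega(R)\le R^{-1/2}$. If $\omega\in\T^d(a,b)\setminus\Omega(R)$, then for $x$ outside a set of measure $\exp(-R^{c_0})$, every eigenpair with $L(E_j)>\gamma$ has a center $n_j\in[1,N]$ such that
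\begin{gather}
|\psi_j(n)|\le\exp\big(-(L(E_j)-R^{-c_0})|n-n_j|\big),\qquad |n-n_j|\ge R,\label{eq:loc}\\
|E_j-E_k|\ge\exp(-C_0SR),\qquad k\ne j.\label{eq:sep}
\end{gather}
\end{mainthm}

The choice $R=\frac13\exp((\log N)^{5\eps})$ gives Theorems A and B of \cite{GSV1}, with smaller exceptional sets and with the rate $\gamma/4$ replaced by $L(E_j)-o(1)$. The choice $R=(\log N)^{C_0}$ is available for almost every $\omega\in\T^d(a,b)$ and all large $N$. At large coupling no frequency has to be removed.

\begin{mainthm}\label{thm:B}
Let $V$ be non-constant. There are $\lambda_0,C_0,c_0>0$, depending on $V,a,b$, such that the following holds for $\lambda\ge\lambda_0$ and every $\omega\in\T^d(a,b)$. If $(\log(\lambda N))^{C_0}\le R\le N$, then for $x$ outside a set of measure $\exp(-R^{c_0})$, the estimates \eqref{eq:loc} and \eqref{eq:sep} hold for all but at most $R$ indices $j$.
\end{mainthm}

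The excluded eigenvalues are those that resonate with a boundary layer of $[1,N]$. They have no counterpart on the whole lattice.

\begin{mainthm}\label{thm:C}
Let $V$ be non-constant, $\omega\in\T^d(a,b)$ and $\lambda\ge\lambda_0(V,a,b)$. For almost every $x\in\T^d$ the operator $H(x)$ has pure point spectrum, and each eigenpair $(E,\psi)$ satisfies
\[
\limsup_{|n|\to\infty}\frac{\log|\psi(n)|}{|n|}\le-L(E)<0.
\]
Moreover, with $c=c(V,a,b)>0$ and $C=C(V,a,b,\lambda)$,
\[
\int_{\T^d}\sup_{s\in\R}\big|\langle\delta_n,e^{-isH(x)}\delta_0\rangle\big|\,dx\le C\exp(-|n|^{c}),\qquad n\in\Z.
\]
\end{mainthm}

One would like to have Theorem~\ref{thm:A} with $\Omega(R)=\emptyset$, and we do not prove this. Besides making $L$ positive, large coupling serves to start the induction of Section~\ref{sec:fixed}, and we have no substitute for it there. We also do not know whether the exceptions in Theorem~\ref{thm:B} occur.

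\section{Basic Tools}\label{sec:tools}

Unless stated otherwise, $\omega\in\T^d(a,b)$. We work in one of two regimes.
\begin{itemize}
\item[(P)] Here $\lambda=1$. A real $E$ is {\em admissible} if $|E|\le\|V\|_\infty+3$ and $L(E)>\gamma$. A number is {\em large} if it exceeds a constant $C(V,a,b,\gamma)$.
\item[(L)] Here $V$ is non-constant and $\lambda\ge\lambda_0(V,a,b)$. Every real $E$ with $|E|\le\lambda\|V\|_\infty+3$ is {\em admissible}. A number is {\em large} if it exceeds $(\log\lambda)^{C(V,a,b)}$.
\end{itemize}
These thresholds are raised finitely many times. In particular, a fixed power of $S$ is negligible compared with a fixed positive power of a large number. The constants $C,c$ never depend on $\lambda$. We often write $L$ for $L(E)$. Note that $L\le CS$ and $\|H(x)-H(x')\|\le C\lambda|x-x'|$.

\subsection{Large Deviations Estimates}

The next statement combines the large deviations theorem for determinants, the uniform upper bound, and the rate of convergence of the finite scale Lyapunov exponents. These results go back to \cite{GS01,GS08}. See \cite[Section 2]{GSV1} for regime (P), and \cite[Sections 2, 3]{GSV2} for the dependence on $\lambda$ in regime (L). We have decreased the exponents to absorb the constants.

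\begin{theorem}\label{thm:LDT}
There is $\sigma=\sigma(d,a,b)\in(0,1/10)$ such that for admissible $E$ and intervals $J$ of large length,
\begin{gather}
\mes\{x:\log|f_J(x,E)|<|J|L(E)-|J|^{1-\sigma}\}\le\exp(-|J|^{2\sigma}),\label{eq:LDT}\\
\log|f_{J'}(z,E)|\le|J'|L(E)+|J|^{1-\sigma},\qquad J'\subset J,\quad|\operatorname{Im}z|<1/|J|.\label{eq:upper}
\end{gather}
In regime {\rm(L)}, the bounds \eqref{eq:upper} and $L(E)\ge1$ hold for all complex $E$ with $|E|\le2\lambda\|V\|_\infty$.
\end{theorem}

We also use a uniform {\L}ojasiewicz inequality. If $g$ is analytic and bounded by $C'$ on a fixed complex neighborhood of $\T^d$, and $\max_{\T^d}|g|\ge1/C'$, then
\begin{equation}\label{eq:Loj}
\mes\{x\in\T^d:|g(x)|\le\delta\}\le C\delta^c,
\end{equation}
where $C,c$ depend only on $C'$ and the neighborhood. This follows from Cartan's estimate on the lines through a maximum point of $|g|$.

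\subsection{Resonant Sites}

For real $x,E$ and a finite interval $J$ put
\begin{align*}
s^0_J(x,E)&=\dist(E,\spec H_J(x)),\\
s_J(x,E)&=\min\{\|(H(x)-E)\phi\|:\ \supp\phi\subset J,\ \|\phi\|=1\}.
\end{align*}
Then $s_J^0\le s_J$, and $s_J$ decreases as $J$ grows. Unlike $s_J^0$, the quantity $s_J$ ignores the states created by the boundary condition. For $J=[p,q]$ and complex $z,E$ let
\[
D_J(z,E)=\Big(\sum_{p-1\le i<j\le q+1}|f_{[i+1,j-1]}(z,E)|^2\Big)^{1/2}.
\]
Consider $H(x)-E$ as a matrix with columns in $J$ and rows in $[p-1,q+1]$. Its least singular value is $s_J$. Deleting the rows $i<j$ leaves the minor $\pm f_{[i+1,j-1]}$. By the Cauchy--Binet formula, $D_J$ is therefore the product of the singular values.

\begin{lemma}\label{lem:spectral}
Let $E$ be admissible and $|J|$ large. If $s_J(x,E)\ge\exp(-|J|^\sigma)$, then $\log D_J(x,E)\ge|J|L-2|J|^{1-\sigma}$. The same holds with $s_J^0,|f_J|$ in place of $s_J,D_J$.
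\end{lemma}

\begin{proof}
By \eqref{eq:LDT} there is $x'$ with $|x-x'|\le\exp(-|J|^{2\sigma}/(2d))$ and
\[
\log D_J(x',E)\ge\log|f_J(x',E)|\ge|J|L-|J|^{1-\sigma}.
\]
Passing from $x$ to $x'$ moves each singular value by at most $C\lambda|x-x'|\le|J|^{-1}\exp(-|J|^\sigma)$. So their product grows by a factor of at most $e$.
\end{proof}

\begin{defi}
Let $\Lambda_\ell(n)=[n-\ell,n+\ell]$ and $\Lambda_\ell=\Lambda_\ell(0)$. The site $n$ is {\em $\ell$-resonant} for $(x,E)$ if $s_{\Lambda_\ell(n)}(x,E)<\exp(-\ell^\sigma)$.
\end{defi}

Let $E$ be admissible, $|J|$ large, $J'=[p,q]\subset J$, and $\log|f_{J'}(x,E)|\ge|J'|L-K$. Cramer's rule and \eqref{eq:upper} bound the $(i,j)$ entry of $(H_{J'}-E)^{-1}$ by $\exp(K+2|J|^{1-\sigma}-L(|i-j|+1))$. Hence for any sequence $\phi$ and $n\in J'$,
\begin{multline}\label{eq:Poisson}
|\phi(n)|\le e^{K+2|J|^{1-\sigma}}\Big(e^{-L(n-p+1)}|\phi(p-1)|+e^{-L(q+1-n)}|\phi(q+1)|\\
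+|J|\max_{J'}|(H-E)\phi|\Big).
\end{multline}
If $\log D_J\ge|J|L-K$, then the largest term of $D_J$ and \eqref{eq:upper} give $J'\subset J$ with
\begin{equation}\label{eq:select}
\log|f_{J'}|\ge|J|L-K-\log(|J|+2),\qquad L\,|J\setminus J'|\le K+2|J|^{1-\sigma}.
\end{equation}

\begin{lemma}\label{lem:contract}
Let $E$ be admissible, $\ell$ large, and $\kappa_\ell=\exp(-L(\ell+1)+\ell^{1-\sigma/2})$. We have
\begin{equation}\label{eq:contract}
|\phi(n)|\le\kappa_\ell\max_{\Lambda_{\ell+1}(n)}|\phi|+e^\ell\max_J|(H-E)\phi|
\end{equation}
in each of the following cases.
\begin{enumerate}
\item[(a)] $J=\Lambda_\ell(n)$ and $n$ is not $\ell$-resonant.
\item[(b)] $\phi$ vanishes outside an interval $\Lambda\ni n$ with $|\Lambda|\ge\ell$, $J=\Lambda_\ell(n)\cap\Lambda$, and $\log|f_J|\ge|J|L-2|J|^{1-\sigma}$. The last condition holds if $s^0_J\ge\exp(-\ell^\sigma)$.
\end{enumerate}
Also, if $|J|$ is large, $\log D_J\ge0.99L|J|$, and $n$ is in the middle third of $J$, then
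\begin{equation}\label{eq:third}
|\phi(n)|\le e^{-L|J|/4}\sup|\phi|+e^{L|J|}\max_J|(H-E)\phi|.
\end{equation}
\end{lemma}

\begin{proof}
For (a), Lemma~\ref{lem:spectral} gives \eqref{eq:select} with $K=2|J|^{1-\sigma}$, and we apply \eqref{eq:Poisson}. For (b), apply \eqref{eq:Poisson} with $J'=J$. At an end where $J$ is truncated the boundary term vanishes. For \eqref{eq:third}, use \eqref{eq:select} with $K=0.01L|J|$. Then $n$ is at distance at least $0.3|J|$ from the ends of $J'$, and the prefactor in \eqref{eq:Poisson} is at most $e^{0.02L|J|}$.
\end{proof}

\begin{cor}\label{cor:cover}
Let $E$ be admissible, $\ell$ large, and $\phi$ a unit vector supported in an interval $J$ with $\|(H-E)\phi\|<|J|^{-1}e^{-2\ell}$. Then each maximum point of $|\phi|$ is $\ell$-resonant. In particular, $s_J\ge|J|^{-1}e^{-2\ell}$ if $J$ has no $\ell$-resonant site.
\end{cor}

\begin{proof}
Since $\max|\phi|\ge|J|^{-1/2}$, the inequality \eqref{eq:contract} fails at a maximum point.
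\end{proof}

\subsection{Wegner's Estimate and the Lyapunov Exponent}

\begin{lemma}\label{lem:Wegner}
If $E$ is admissible, $P$ is large and $|J|\ge P$, then
\[
\mes\{x:s_J^0(x,E)<e^{-P}\}\le|J|\exp(-P^\sigma).
\]
\end{lemma}

\begin{proof}
Let $\ell=\lfloor P/2\rfloor$, and let $\phi$ be an eigenvector of $H_J(x)$ with eigenvalue within $e^{-P}$ of $E$. Then \eqref{eq:contract} fails at a maximum point $n$ of $|\phi|$. So $x$ lies in the set \eqref{eq:LDT} for one of the intervals $\Lambda_\ell(n)\cap J$, $n\in J$.
\end{proof}

In particular, for admissible $E$, large $\ell$, and $J\subset\Lambda_\ell$ with $|J|\ge\ell$,
\begin{equation}\label{eq:Wegner}
\mes\{x:s_J^0(x,E)<\eta^{1/3}\}\le\theta,\qquad\eta:=\exp(-\ell^\sigma),\quad\theta:=\exp(-\ell^{\sigma^2/2}).
\end{equation}
We need the weak H\"older continuity of $L$ (see \cite{GS01}) with constants independent of $\lambda$.

\begin{lemma}\label{lem:modulus}
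In regime {\rm(L)}, if $E_0\in\R$, $E\in\C$, and $|E-E_0|\le\lambda r$ with $r<1/2$, then $|L(E)-L(E_0)|\le C\exp(-|\log r|^c)$.
\end{lemma}

\begin{proof}
Let $\mathsf n$ be the density of states measure and $\chi(r)=\sup_{u\in\R}\mathsf n([u-\lambda r,u+\lambda r])$. We claim that $\chi(r)\le C\exp(-|\log r|^c)$. The hopping term has norm $2$, so the min-max principle and \eqref{eq:Loj} give $\chi(r)\le C(r+1/\lambda)^c$. This proves the claim as long as $|\log r|$ is below a fixed power of $\log\lambda$. Otherwise $P=|\log r|/2$ is large and $\lambda r<e^{-P}$. Cutting $\Z$ into intervals of length $n$ and using Lemma~\ref{lem:Wegner}, we get $\chi(r)\le C/n+n\exp(-P^\sigma)$. The claim follows with $n=\lceil\exp(P^\sigma/2)\rceil$.

By the Thouless formula and a dyadic decomposition,
\begin{align*}
|L(E)-L(E_0)|&\le2\sup_{u\in\R}\int\log\Big(1+\frac{\lambda r}{|u-E'|}\Big)\,d\mathsf n(E')\\
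&\le2\sqrt r+2\sum_{k\ge0}(k+2)\chi(2^{-k}\sqrt r).
\end{align*}
This gives the lemma with a smaller $c$.
\end{proof}

\subsection{Semialgebraic Sets}

The degree of a semialgebraic set is the number of polynomials defining it times their maximal degree. Let $X$ be a semialgebraic subset of a fixed cube in $\R^n$, of degree at most $M$, $M\ge2$. In the following facts the constants depend only on the number of variables and on the cube.

\begin{itemize}
\item[(S1)] A set defined from boundedly many such sets by a formula with boundedly many quantified variables is semialgebraic of degree at most $M^C$ \cite[Ch.~14]{BPR}.
\item[(S2)] $X$ is a union of at most $M^C$ images of $(0,1)^{\dim X}$ under $C$-Lipschitz maps. This is the Yomdin--Gromov lemma, in the form of \cite[Theorem 1]{BN}.
\item[(S3)] The $r$-neighborhood of $\partial X$ has measure at most $M^Cr$ for $r<1$. In particular, $\mes X\le M^Cr$ if $X$ contains no ball of radius $r$. This follows from (S1) and (S2), since $\dim\partial X<n$.
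\item[(S4)] Let $X\subset[0,1]^d\times[0,1]^d$, $\mes X\le\delta$, $1\le n_0\le n_1$, and $\log(Mn_1)\le c\log(1/\delta)$. Then the set of $\omega$ such that $(n\omega\bmod\Z^d,\omega)\in X$ for some $n_0\le|n|\le n_1$ has measure at most $M^C/n_0$. This is the method of steep planes; see \cite[Lemma 9.9]{Bou05} and its application in \cite[Section 6]{GSV1}.
\end{itemize}

To use these facts on $\Lambda_\ell$, with $\ell$ large, we replace each entry $\lambda V(x+k\omega)$, $|k|\le\ell$, by a polynomial in $(x,\omega)\in[-4,4]^d\times[0,1]^d$ of degree at most $\ell^C$, with error at most $e^{-\ell}$. The eigenvalues and the functions $s_J^0,s_J$, $J\subset\Lambda_\ell$, then change by at most $e^{-\ell}$. We denote the modified objects by a tilde. Their graphs are semialgebraic of degree at most $\ell^C$. Indeed, by Descartes' rule, the position of a number among the eigenvalues of a symmetric matrix is determined by the signs of the characteristic polynomial and its derivatives.

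\subsection{Superharmonic Functions on a Branched Cover}

The next lemma is a two-constants estimate which does not depend on the number of sheets. The function $v$ singles out the sheets that matter. We write $\D$ for the unit disk.

\begin{lemma}\label{lem:cover}
There is an absolute constant $c>0$ with the following property. Let $\cC$ be a connected Riemann surface and $\pi:\cC\to\D$ a proper holomorphic map, unramified over $[0,1/2]$. Let $v,w:\cC\to[0,\infty]$ be continuous and superharmonic, and let $P,Q,K_0\ge1$. Assume that
\begin{enumerate}
\item[(i)] $v\le c/P$ and $w\ge1$ on a compact set $X\subset\pi^{-1}([0,1/2])$ on which $\pi$ is injective, with $\mes\pi(X)\ge e^{-Q}$;
\item[(ii)] each fiber over $Y=[0,e^{-P}]$ has at most $K_0$ points where $v<1$.
\end{enumerate}
Then there is a point of $\pi^{-1}(Y)$ where $v<1$ and $w\ge c/(K_0Q)$.
\end{lemma}

\begin{proof}
Let $G$ be the Green function of $\cC$, and $g(z,\zeta)=\log|(1-\bar\zeta z)/(z-\zeta)|$ that of $\D$. Recall that $G$ is symmetric. Since $\pi$ is proper,
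\begin{equation}\label{eq:push}
\sum_{q\in\pi^{-1}(\zeta)}G(p,q)=g(\pi(p),\zeta),
\end{equation}
where points are counted with multiplicity. Let $\mu$ be the lift to $X$ of the normalized length on $\pi(X)$. Let $\nu$ be the sum of the lifts to all sheets of the normalized length on $Y$. Let $\nu'$ be the restriction of $\nu$ to $\{v\ge1\}$. The Green potentials $G\mu,G\nu,G\nu'$ are continuous, are harmonic off the supports, and tend to zero as $|\pi|\to1$. By \eqref{eq:push},
\[
G\mu\le CQ,\quad G\nu'\le G\nu\le CP\quad\text{on }\cC,\qquad G\nu\ge\log2\quad\text{on }X.
\]
The inequalities $G\mu\le CQw$ and $G\nu'\le CPv$ hold on the supports of $\mu$ and $\nu'$ respectively. By the minimum principle they hold everywhere. Hence, if $c$ is small,
\[
\int G\mu\,d(\nu-\nu')=\int(G\nu-G\nu')\,d\mu\ge\log2-CP\max_Xv\ge\tfrac12.
\]
The measure $\nu-\nu'$ has mass at most $K_0$ and is carried by $\pi^{-1}(Y)\cap\{v<1\}$. So at some point of this set $CQw\ge G\mu\ge1/(2K_0)$.
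\end{proof}

\section{Localization and Separation in the Absence of Double Resonances}\label{sec:cond}

For exact eigenvectors the following lemma is due to Fr\"ohlich, Spencer and Wittwer \cite[Lemma 4.1]{FSW}. We need it for approximate ones as well.

\begin{lemma}\label{lem:Wronskian}
Let $I\subset\Lambda$ be finite intervals and $0\le\delta\le1$. Let $\phi_1,\phi_2\in\ell^2(\Lambda)$ be real unit vectors with $\|(H_\Lambda-E_i)\phi_i\|\le\delta$ and $\|\phi_i\|_{\ell^2(\Lambda\setminus I)}\le1/10$, where $E_i\in\R$. Then $|E_1-E_2|\le20\delta$ or $|E_1-E_2|\ge e^{-CS|I|}$, with $C$ absolute.
\end{lemma}

\begin{proof}
Let $\eps=|E_1-E_2|$ and assume $20\delta<\eps\le1$. Then $|\langle\phi_1,\phi_2\rangle|\le2\delta/\eps\le1/10$. Extend $\phi_i$ by zero and let $p=\min I$. Summing $\phi_2H\phi_1-\phi_1H\phi_2$ over the sites left of $p$ gives
\[
|\phi_1(p-1)\phi_2(p)-\phi_1(p)\phi_2(p-1)|\le\eps+2\delta\le2\eps.
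\]
So some $\phi=c_1\phi_1+c_2\phi_2$ with $c_1^2+c_2^2=1$ has $|\phi(p-1)|,|\phi(p)|\le\sqrt{2\eps}$. Since $\|(H_\Lambda-E_1)\phi\|\le2\eps$, the difference equation yields $\|\phi\|_{\ell^2(I)}\le e^{CS|I|}\sqrt\eps$. On the other hand $\|\phi\|^2\ge0.9$ and $\|\phi\|^2_{\ell^2(\Lambda\setminus I)}\le0.02$, so $\|\phi\|_{\ell^2(I)}\ge1/2$.
\end{proof}

\begin{prop}\label{prop:cond}
Let $\ell$ be large, $\ell^2\le R\le N$, and let $E_j$ be an admissible eigenvalue of $H_{[1,N]}(x)$. Let $I$ be an interval with $|I|\le R/\ell$. Assume that for each $n\in[1,N]\setminus I$, either $\Lambda_\ell(n)\subset[1,N]$ and $n$ is not $\ell$-resonant for $(x,E_j)$, or $s^0_{\Lambda_\ell(n)\cap[1,N]}(x,E_j)\ge\exp(-\ell^\sigma)$. Then \eqref{eq:loc} holds with $\ell^{-\sigma/3}$ in place of $R^{-c_0}$, and \eqref{eq:sep} holds with an absolute constant.
\end{prop}

\begin{proof}
Extend $\psi_j$ by zero. At every $n\notin I$ it satisfies \eqref{eq:contract} without the last term. So a maximum point $n_j$ of $|\psi_j|$ lies in $I$, and iteration gives $|\psi_j(n)|\le\kappa_\ell^{\dist(n,I)/(\ell+1)}$. For $|n-n_j|\ge R$ we have $\dist(n,I)\ge(1-1/\ell)|n-n_j|$, which proves \eqref{eq:loc}.

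If $|E_k-E_j|\le e^{-R}$, apply \eqref{eq:contract} to $\psi_k$ at the energy $E_j$. Since $\kappa_\ell+e^{\ell-R}\le1/2$, we get $|\psi_k(n)|\le2^{-\dist(n,I)/(\ell+1)}$. Thus $\psi_j$ and $\psi_k$ have norm at most $1/10$ on $\{|n-n_j|\ge R\}$. Lemma~\ref{lem:Wronskian} with $\delta=0$ gives \eqref{eq:sep}.
\end{proof}

\section{Elimination of Double Resonances by Removing Frequencies}\label{sec:remove}

In this section we are in regime (P), and $\eta,\theta$ are as in \eqref{eq:Wegner}.

\begin{prop}\label{prop:remove}
Let $c_1=\sigma^2/4$ and fix $C_1\ge1$. For every large $\ell$ there is a set $\Omega_\ell$ with $\mes\Omega_\ell\le\ell^{C(d)-C_1}$ and the following property. Let $\omega\in\T^d(a,b)\setminus\Omega_\ell$ and $\ell^{C_1}\le|n|\le\exp(\ell^{c_1})$. Then the set of $x$ such that
\begin{equation}\label{eq:double}
s_I^0(x,E)<\eta,\qquad s_J^0(x+n\omega,E)<\eta
\end{equation}
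for some admissible $E$ and some intervals $I,J\subset\Lambda_\ell$ of length at least $\ell$, has measure at most $\exp(-3\ell^{c_1})$.
\end{prop}

\begin{proof}
There are at most $C\ell^4$ pairs $I,J$, so we may fix one. Let $r_1=\theta^{1/(2d)}$ and $r_2=r_1^{1/(2d)}$. For arbitrary $\omega\in[0,1]^d$ and $E\in\R$ put
\[
Z(\omega,E)=\{y\in[0,2]^d:\tilde s_J^0(y,\omega,E)\le6\eta\}.
\]
Call $(\omega,E)$ {\em thin} if $Z(\omega,E)$ contains no ball of radius $r_1$. In that case $\mes Z(\omega,E)\le\ell^Cr_1$ by (S3). By \eqref{eq:Wegner}, $(\omega,E)$ is thin whenever $\omega\in\T^d(a,b)$ and $E$ is admissible.

Let $\cA$ be the set of $(x,t,\omega)\in[0,1]^{3d}$ for which there is $E$ such that $(\omega,E)$ is thin and
\[
\tilde s_I^0(x,\omega,E)\le2\eta,\qquad\tilde s_J^0(x+t,\omega,E)\le2\eta.
\]
Fix $(x,\omega)$. The energies that occur lie in $|I|$ intervals of length $4\eta$. If $E_*$ is one of them, then every $t$ belonging to an energy in the same interval has $x+t\in Z(\omega,E_*)$. Hence $\mes\cA\le\ell^Cr_1$.

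Let $\cT$ be the set of $(t,\omega)$ for which the section $\{x:(x,t,\omega)\in\cA\}$ contains a ball of radius $r_2$. By (S1), $\cA$ and $\cT$ have degree at most $\ell^C$. By Fubini's theorem, $\mes\cT\le\ell^Cr_1r_2^{-d}\le r_1^{1/3}$. Let $\Omega_\ell$ be the set of $\omega$ with $(n\omega\bmod\Z^d,\omega)\in\cT$ for some $n$ in the stated range. Its measure is bounded by (S4).

If $\omega\in\T^d(a,b)\setminus\Omega_\ell$, the phases satisfying \eqref{eq:double} lie in a section of $\cA$ with no ball of radius $r_2$. By (S3) they have measure at most $\ell^Cr_2$, which is more than enough.
\end{proof}

\section{Sparse Scales at a Fixed Frequency}\label{sec:sparse}

From now on $\omega\in\T^d(a,b)$ is fixed. The next result holds in both regimes. It takes over the role that Bourgain's elimination of multiple resonances \cite{Bou07} has in \cite{GSV1}, but it removes phases instead of frequencies.

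\begin{prop}\label{prop:sparse}
Fix $\eps\in(0,1)$. There is $A=A(\eps,d,b)\ge1$ such that for every large $\ell$ there is a set $\cE_\ell\subset\T^d$, $\mes\cE_\ell\le\exp(-\ell^{\sigma^2/4})$, with the following property. If $x\notin\cE_\ell$, $E$ is admissible, and $0$ is $\ell$-resonant for $(x,E)$, then for some integer $N\in[\ell^{1/\eps},\ell^A]$ the interval $[-N,N]$ contains at most $N^\eps$ sites that are $\ell$-resonant for $(x,E)$.
\end{prop}

\begin{proof}
Let $\eta,\theta$ be as in \eqref{eq:Wegner} and $\rho=\theta^{1/(4d)}$. Let $F_1(y)<\dots<F_{2\ell+1}(y)$ be the eigenvalues of $\tilde H_{\Lambda_\ell}(y)$, and let $t_n\in[0,1)^d$ represent $n\omega$. For $t\in[0,1]^d$ put
\[
Z_{ij}(t)=\{y\in[-1,2]^d:|F_i(y)-F_j(y+t)|\le3\eta\}.
\]
Let $\cE_\ell$ be the set of $x\in[0,1)^d$ within $\rho$ of $\partial Z_{ij}(t_n)$ for some $i,j$ and some $|n|\le\ell^A$. The measure bound follows from (S3).

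Let $x,E$ be as in the statement. Choose $i$ with $|F_i(x)-E|\le3\eta/2$. If $n$ is resonant and $|n|\le\ell^A$, then $x\in Z_{ij}(t_n)$ for some $j$. Since $x\notin\cE_\ell$, it follows that
\[
t_n\in T_j:=\{t\in[0,1]^d:B(x,\rho)\subset Z_{ij}(t)\}.
\]

\smallskip
{\em Step 1: the sets $T_j$ lie in few parallel slabs.}
Let $t,t'\in T_j$ with $|t-t'|\le\rho/2$, and $y\in B(x,\rho/2)$. Both $F_i(y)$ and $F_i(y+t'-t)$ are within $3\eta$ of $F_j(y+t')$. Thus
\begin{equation}\label{eq:period}
|F_i(y+t'-t)-F_i(y)|\le6\eta.
\end{equation}
Let $W$ be the set of unit vectors $(t'-t)/\sqrt\eta$, where $t,t'$ lie in the same $T_j$ and $|t-t'|=\sqrt\eta$. Take $e_1,\dots,e_d\in W$ and consider the parallelepiped $x+\sum_k[0,\rho/(3d)]e_k$. Each of its points is within $d\sqrt\eta$ of a point reached from $x$, inside $B(x,\rho/2)$, by at most $\eta^{-1/2}$ steps $\sqrt\eta\,e_k$. By \eqref{eq:period}, we have $s^0_{\Lambda_\ell}(\cdot,E)\le C\lambda\sqrt\eta<\eta^{1/3}$ on the parallelepiped. By \eqref{eq:Wegner} its volume is at most $\theta$. Therefore $|\det(e_1,\dots,e_d)|\le\sqrt\theta=\rho^{2d}$.

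It follows that there is a unit vector $\xi$ with $|\xi\cdot e|\le\rho^2$ for all $e\in W$. Otherwise we could choose $e_1,\dots,e_d\in W$, each at distance more than $\rho^2$ from the span of the preceding ones.

By (S1) and (S2), each $T_j$ is a union of at most $\ell^C$ {\em pieces}, such that two points $t,t'$ of one piece are joined in $T_j$ by a path of length at most $C$. Divide this path into chords of length $\sqrt\eta$ and one shorter chord. We obtain
\begin{equation}\label{eq:slab}
|\xi\cdot(t-t')|\le C\rho^2+\sqrt\eta\le\rho.
\end{equation}

\smallskip
{\em Step 2: orbit points in a slab.}
Regard $\omega$ as a point of $[0,1)^d$ and let
\[
\Xi(N)=\{(n,k)\in\Z\times\Z^d:|n|\le2N,\ |n\omega-k|\le\sqrt d,\ |\xi\cdot(n\omega-k)|\le\rho\}.
\]
Let $(n_s,k_s)$, $1\le s\le d$, be linearly independent integer vectors of norm at most $CN$. Up to sign, $\det(n_s\omega-k_s)_s$ is the determinant with rows $(1,\omega)$ and $(n_s,k_s)$. So it equals $q_0+q\cdot\omega$, with $(q_0,q)\in\Z^{1+d}\setminus\{0\}$ and $|q|\le CN^d$. By \eqref{eq:DC},
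\begin{equation}\label{eq:det}
|\det(n_s\omega-k_s)_s|\ge cN^{-db}.
\end{equation}
For vectors from $\Xi(N)$ this determinant is at most $C\rho$. Hence $\Xi(N)$ spans a space of dimension at most $d-1$ when $N\le\ell^A$.

Let $\Gamma$ be a sufficiently big integer and $A=\Gamma^{d+1}$. Among the $d+1$ scales $\ell^{\Gamma},\ell^{\Gamma^2},\dots,\ell^{A}$ there are two consecutive ones, $N'$ and $N=(N')^\Gamma$, for which $\Xi(N')$ and $\Xi(N)$ have the same span. Take a basis $(n_s,k_s)$ of this span from $\Xi(N')$. Complete it to $d$ independent vectors using coordinate vectors of $\{0\}\times\Z^d$.

Any $(n,k)\in\Xi(N)$ is a combination $\sum c_s(n_s,k_s)$, so $n\omega-k=\sum c_s(n_s\omega-k_s)$. Cramer's rule and \eqref{eq:det} give $|c_s|\le C(N')^{db}$. Therefore $|n|\le C(N')^{db+1}$.

By \eqref{eq:slab}, two sites $n,n'\in[-N,N]$ with $t_n,t_{n'}$ in one piece thus satisfy $|n-n'|\le C(N')^{db+1}$. So $[-N,N]$ has at most $\ell^C(N')^{db+2}$ resonant sites. This is at most $N^\eps$, and $N\ge\ell^{1/\eps}$, if $\Gamma=\Gamma(\eps,d,b)$ is big enough.
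\end{proof}

\section{Propagation of Resonances along the Spectral Curve}\label{sec:prop}

In this section and the next we are in regime (L). For $t\in\T^d$ let
\[
\cR_m(t,P)=\{x\in\T^d:\ s_{\Lambda_m}(x,E)<e^{-P}\text{ and }s_{\Lambda_m}(x+t,E)<e^{-P}\text{ for some }E\in\R\}.
\]
The next proposition turns a weak bound on the measure of these sets into a strong one. Nothing is assumed about $t$.

\begin{prop}\label{prop:upgrade}
There are $0<\beta\le\alpha<1/10$ and $C_*\ge2$, independent of $\lambda$, such that the following holds for all large $m$ and all $t\in\T^d$. If
\begin{equation}\label{eq:weak}
\mes\cR_{2m}(t,m^{2\alpha})\le\exp(-(\log m)^{C_*}),
\end{equation}
then
\begin{equation}\label{eq:strong}
\mes\cR_m(t,m^\sigma)\le\exp(-m^\beta).
\end{equation}
\end{prop}

\begin{proof}
Let $\eps=\sigma^2/100$, take $A$ from Proposition~\ref{prop:sparse}, and set
\[
\alpha=\frac{\sigma}{8A},\qquad\beta=\frac{\alpha\sigma^2}{4},\qquad\ell=\lfloor m^{4\alpha}\rfloor,\qquad\rho=\exp\Big(-\frac{(\log m)^{C_*}}{2d}\Big).
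\]
By Lemma~\ref{lem:modulus} we can fix $C_*$ so that
\begin{equation}\label{eq:osc}
|L(E)-L(E_0)|\le1/m\quad\text{whenever }E_0\in\R,\ |E-E_0|\le\lambda m\rho.
\end{equation}
Assume that \eqref{eq:weak} holds and \eqref{eq:strong} fails. Remove from $\cR_m(t,m^\sigma)$ all $x$ with $x+n\omega\in\cE_\ell$ for some $|n|\le m$. A set of measure at least $\frac12\exp(-m^\beta)$ remains.

\smallskip
{\em Step 1: the data attached to a resonant phase.}
Let $x$ be in the remaining set. There are $E$ and unit vectors $\phi,\phi'$ supported in $\Lambda_m$ with
\[
\|(H(x)-E)\phi\|,\ \|(H(x+t)-E)\phi'\|<\exp(-m^\sigma).
\]
Let $n_0,n_1$ be maximum points of $|\phi|,|\phi'|$. By Corollary~\ref{cor:cover}, $n_0$ is $\ell$-resonant for $(x,E)$. Proposition~\ref{prop:sparse} gives $N\le m^{\sigma/2}$ such that the set $\cN$ of $\ell$-resonant sites in $\Lambda_N(n_0)$ has at most $K:=N^\eps$ elements, and $K\ge\ell$. Put $h=\lceil K^{3/\sigma}\rceil$, so that
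\begin{equation}\label{eq:Kh}
K^3h\le2N^{0.06\sigma}.
\end{equation}
By Corollary~\ref{cor:cover} and Lemma~\ref{lem:spectral}, every interval $J\subset\Lambda_N(n_0)\setminus\cN$ with $|J|\ge h/11$ satisfies
\begin{equation}\label{eq:free}
\log D_J(x,E')\ge|J|L(E')-2|J|^{1-\sigma}\qquad\text{for real }E',\ |E'-E|\le e^{-\sqrt N}.
\end{equation}

On each side of $n_0$ the set $\Lambda_N(n_0)\setminus\cN$ contains an interval of length at least $N^{0.9}$. Apply \eqref{eq:free} and \eqref{eq:select} to the central $h$ sites of each of these two intervals. We get intervals $J_-<n_0<J_+$ with
\[
0.99h\le|J_\pm|\le h,\qquad\log|f_{J_\pm}(x,E)|\ge hL(E)-3h^{1-\sigma}.
\]
Let $I=[p,q]$ be the convex hull of $J_-\cup J_+$. No site within $N^{0.9}/3$ of $p-1$ or $q+1$ is $\ell$-resonant. Iterating \eqref{eq:contract} gives $|\phi(p-1)|,|\phi(q+1)|\le e^{-2\sqrt N}$. Also $|\phi(n_0)|\ge(2m+1)^{-1/2}$. Restricting $\phi$ to $I$, we see that for some $j$ the $j$-th eigenvalue $F(x)$ of $H_I(x)$ satisfies $|F(x)-E|\le e^{-\sqrt N}$.

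Next we cover $I$ away from $\cN$. For each $n\in I$ with $r:=\dist(n,\cN\cup\{p,q\})\ge h/4$, choose $i,k$ with $r/8<2^i\le r/4$ and $k2^i\le n<(k+1)2^i$. The interval $[(k-1)2^i,(k+2)2^i)$ lies in $I\setminus\cN$, has length at least $h/11$, and contains $n$ in its middle third. For each $i$ at most $CK$ such intervals arise. Let $\cJ$ consist of all of them, together with $J_\pm$. Then $\#\cJ\le CK\log N$.

Write $\Delta_J=|f_J|$ for the two members $J_\pm$ of $\cJ$, and $\Delta_J=D_J$ for the others. We have
\begin{equation}\label{eq:good}
\log\Delta_J(x,F(x))\ge|J|L(F(x))-5|J|^{1-\sigma},\qquad J\in\cJ.
\end{equation}
For $J_\pm$ this follows from \eqref{eq:osc} and $|\partial_Ef_{J_\pm}|\le e^{CSh}\le e^{\sqrt N}$. For the others it is \eqref{eq:free}.

Finally let $J_*=\Lambda_{\lfloor N^{1/4}\rfloor}(n_1)$. Since $\|(H(x+t)-F(x))\phi'\|\le2e^{-\sqrt N}$, the inequality \eqref{eq:third} fails for $\phi'$ and $J_*$ at $n_1$. Hence
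\begin{equation}\label{eq:bad}
\log D_{J_*}(x+t,F(x))\le0.99\,|J_*|L(F(x)).
\end{equation}
Note that $I,J_*\subset\Lambda_{2m}$.

\smallskip
{\em Step 2: choice of a line.}
There are at most $m$ values of $N$, and for each of them at most $\exp(CK\log m)$ values of $(n_0,n_1,\cN,J_\pm,j)$. Also $m^\beta\le K$. So we can fix all these data in such a way that the closed set $X_0$ of phases satisfying \eqref{eq:good} and \eqref{eq:bad} has measure at least $\exp(-K^{3/2})$.

Some ball of radius $\rho$ meets $X_0$ in at least this proportion of its volume. By \eqref{eq:weak} the same ball contains a point
\begin{equation}\label{eq:xstar}
x_*\notin\cR_{2m}(t,m^{2\alpha}).
\end{equation}
Using polar coordinates at $x_*$, we find a unit vector $e$ such that, with $z(\zeta)=x_*+4\rho\zeta e$,
\[
\mes\{\zeta\in[0,1/2]:z(\zeta)\in X_0\}\ge\exp(-K^2).
\]

\smallskip
{\em Step 3: the curve.}
Consider the normalization of
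\[
\{(\zeta,E)\in\D\times\C:f_I(z(\zeta),E)=0\}.
\]
Each component is a proper cover of $\D$. It is unramified over real $\zeta$, because there the eigenvalues are simple. Let $\cC$ be the component containing the real branch $E=F(z(\zeta))$. Let $X\subset\cC$ be the part of this branch with $\zeta\in[0,1/2]$ and $z(\zeta)\in X_0$.

Since $H_I(x_*)$ is self-adjoint, all eigenvalues of $H_I(z(\zeta))$ lie within $C\lambda\rho$ of its spectrum. As $\cC$ is connected, $|E-F(x_*)|\le C\lambda N\rho\le\lambda m\rho$ on $\cC$. Put $L_0=L(F(x_*))$. By \eqref{eq:osc} we have $|L(E)-L_0|\le1/m$ on $\cC$. By \eqref{eq:upper}, the functions
\begin{align*}
u_J&=L_0+2|J|^{-\sigma}-|J|^{-1}\log\Delta_J(z(\zeta),E),\qquad J\in\cJ,\\
u_*&=L_0+2|J_*|^{-\sigma}-|J_*|^{-1}\log D_{J_*}(z(\zeta)+t,E)
\end{align*}
are therefore non-negative on $\cC$. They are superharmonic, because $\Delta_J$ and $D_{J_*}$ are norms of holomorphic vectors that do not vanish identically. Let
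\[
v=200\sum_{J\in\cJ}u_J,\qquad w=200\,u_*.
\]
By \eqref{eq:good}, \eqref{eq:bad} and $L\ge1$,
\begin{equation}\label{eq:onX}
v\le CK(\log N)h^{-\sigma}\le CK^{-2}\log N,\qquad w\ge1\qquad\text{on }X.
\end{equation}

\smallskip
{\em Step 4: the sheets with $v<1$.}
Let $(\zeta,E)\in\cC$ with $\zeta$ real and $v<1$. Let $y=z(\zeta)$, and let $\psi$ be the corresponding unit eigenvector of $H_I(y)$, extended by zero. Then $\log\Delta_J(y,E)\ge0.99|J|L(E)$ for all $J\in\cJ$. We claim that
\[
|\psi(n)|\le e^{-h/50}\quad\text{whenever }\dist(n,\cN)\ge h/4.
\]
If $n\in I$ is within $h/4$ of $p$ or $q$, this follows from \eqref{eq:Poisson} on $J_-$ or $J_+$, since $\psi(p-1)=\psi(q+1)=0$. Otherwise it follows from \eqref{eq:third}.

So $\psi$ has at least half of its mass on a fixed set of at most $Kh$ sites. By orthogonality, a real fiber of $\cC$ has at most $2Kh$ points with $v<1$. At each of them
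\begin{equation}\label{eq:sI}
s_I(y,E)\le|\psi(p)|+|\psi(q)|\le2e^{-h/50}\le e^{-K}.
\end{equation}

\smallskip
{\em Step 5: conclusion.}
By \eqref{eq:onX} and Step 4, Lemma~\ref{lem:cover} applies with $P=K$, $Q=K^2$ and $K_0=2Kh$. It gives a real point $(\zeta,E)$ such that $y=z(\zeta)$ satisfies $|y-x_*|\le e^{-K}$ and \eqref{eq:sI}, and such that $u_*\ge c/(K^3h)$. By \eqref{eq:Kh} and $|J_*|\ge N^{1/4}$, this exceeds $5|J_*|^{-\sigma}$. Hence
\[
\log D_{J_*}(y+t,E)<|J_*|L(E)-2|J_*|^{1-\sigma}.
\]
Lemma~\ref{lem:spectral} yields $s_{J_*}(y+t,E)<\exp(-|J_*|^\sigma)\le e^{-K}$. Together with \eqref{eq:sI} and $K\ge\ell$, this gives
\[
s_{\Lambda_{2m}}(x_*,E),\ s_{\Lambda_{2m}}(x_*+t,E)\le C\lambda e^{-K}<\exp(-m^{2\alpha}),
\]
contrary to \eqref{eq:xstar}.
\end{proof}

\section{Elimination of Double Resonances at a Fixed Frequency}\label{sec:fixed}

We keep the constants $\alpha,\beta,C_*$. A shift $t$ is {\em $m$-separated} if $\|t-k\omega\|\ge\exp(-m^\alpha)$ for all integers $|k|\le5m$.

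\begin{theorem}\label{thm:fixed}
Assume regime {\rm(L)}, and that $V$ has no non-zero period in $\T^d$. Then $\mes\cR_m(t,m^\sigma)\le\exp(-m^\beta)$ for every large $m$ and every $m$-separated $t$.
\end{theorem}

\begin{remark}\label{rem:cluster}
Suppose the theorem holds at the scale $m$, and let $\Lambda$ be an interval with $|\Lambda|\le\exp(m^{\beta/2})$. By \eqref{eq:DC}, $n\omega$ is $m$-separated for $5m<|n|\le|\Lambda|$. So for $x$ outside a set of measure $|\Lambda|^2\exp(-m^\beta)$, and for every $E$, the $m$-resonant sites in $\Lambda$ are within $5m$ of each other.
\end{remark}

We prove the theorem by induction on $m$. By Proposition~\ref{prop:upgrade} it is enough to verify \eqref{eq:weak}, and this is done in the next two lemmas. Throughout, $m$ is large, $t$ is $m$-separated, and $P=m^{2\alpha}$. If $t'=t-k\omega$ with $|k|\le5m$, then
\begin{equation}\label{eq:recenter}
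\cR_{2m}(t,P)\subset\cR_{7m}(t',P),\qquad\|t'\|\ge\exp(-m^\alpha).
\end{equation}
We identify a small shift $t'$ with its shortest representative in $\R^d$.

\begin{lemma}\label{lem:first}
The bound \eqref{eq:weak} holds if $(\log m)^{2C_*}\le\log\lambda$.
\end{lemma}

\begin{proof}
We use a transversality property of $V$ in the spirit of \cite{Eli,CSZ}. The functions $(V(\cdot+u)-V)/\|u\|$, $u\in\T^d\setminus\{0\}$, are uniformly bounded on a complex neighborhood of $\T^d$. Their maxima on $\T^d$ are bounded below. Otherwise, in the limit, $V$ would have a non-zero period or be constant in some direction, which also gives a period. So \eqref{eq:Loj} gives, for all $u$,
\begin{equation}\label{eq:trans}
\mes\{x:|V(x+u)-V(x)|<\lambda^{-1/8}\|u\|\}\le C\lambda^{-c}.
\end{equation}
We will remove $Cm^2$ translates of such sets. Their total measure is at most $\exp(-\sqrt{\log\lambda})\le\exp(-(\log m)^{C_*})$.

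Suppose first that $\|t-k\omega\|\ge\lambda^{-1/2}$ for all $|k|\le5m$. After the removal, each diagonal entry of $H_{\Lambda_{2m}}(x)$ differs from each diagonal entry of $H_{\Lambda_{2m}}(x+t)$ by at least $\lambda^{3/8}$. The two spectra are then at least $\lambda^{3/8}-4$ apart, so $x\notin\cR_{2m}(t,P)$.

Otherwise we have \eqref{eq:recenter} with $\|t'\|<\lambda^{-1/2}$. By \eqref{eq:trans} and \eqref{eq:DC} we may assume that for all distinct $i,j\in\Lambda_{7m}$,
\[
|V(x+i\omega)-V(x+j\omega)|\ge\lambda^{-1/4},\qquad|V(x+t'+i\omega)-V(x+i\omega)|\ge\lambda^{-1/8}\|t'\|.
\]
On the segment from $x$ to $x+t'$ the diagonal entries of $H_{\Lambda_{7m}}$ stay $\lambda^{3/4}/2$ apart. So there is exactly one eigenvalue $F_i$ within $2$ of the $i$-th entry, and its eigenvector has mass $1-O(\lambda^{-3/2})$ at $i$. By the Hellmann--Feynman formula,
\[
F_i(x+t')-F_i(x)=\lambda\big(V(x+t'+i\omega)-V(x+i\omega)\big)+O(\lambda^{-1/2}\|t'\|).
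\]
Hence $|F_i(x+t')-F_j(x)|\ge\|t'\|>2e^{-P}$ for all $i,j$, and $x\notin\cR_{7m}(t',P)$.
\end{proof}

\begin{lemma}\label{lem:step}
The bound \eqref{eq:weak} holds if $(\log m)^{2C_*}>\log\lambda$ and Theorem~\ref{thm:fixed} holds at all large scales below $m$.
\end{lemma}

\begin{proof}
Let $m_1=\lceil(\log m)^{C_2}\rceil$ and $m_2=m_1^{\lceil3/\beta\rceil}$. We fix $C_2$, independent of $\lambda$, so that $m_1$ is large and $m_1^\beta\ge(\log m)^{4C_*}$. If $\lambda_0$ is big enough, then $m_2\le m^\alpha$. So the theorem holds at the scales $m_1$ and $m_2$.

Let $n\le7m$, and suppose that $\|u-k\omega\|\ge\exp(-m_2^\alpha)$ for $|k|\le2n+m$. If $x\in\cR_n(u,P/2)$, then Corollary~\ref{cor:cover} gives $i,j\in\Lambda_n$ with $x+i\omega\in\cR_{m_2}(u+(j-i)\omega,m_2^\sigma)$. These shifts are $m_2$-separated. Therefore
\begin{equation}\label{eq:far}
\mes\cR_n(u,P/2)\le Cm^2\exp(-m_2^\beta)\le\exp(-m_1^3/2).
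\end{equation}
If this applies with $u=t$ and $n=2m$, we are done. Otherwise we have \eqref{eq:recenter} with $\|t'\|<\exp(-m_2^\alpha)$. In that case we will show that a resonance for $t'$ forces one for a multiple of $t'$ to which \eqref{eq:far} applies.

Write $s=s_{\Lambda_{7m}}$ and $\delta=\exp(-m_1^2)$. Let $\cE$ be the exceptional set of Remark~\ref{rem:cluster} for the scale $m_1$ and the interval $\Lambda_{7m}$. Its measure is at most $\frac12\exp(-(\log m)^{C_*})$. We claim that for $x\notin\cE$,
\begin{equation}\label{eq:unique}
s(x,E),\,s(x,E')\le3e^{-P},\quad|E-E'|\le\delta\quad\Longrightarrow\quad|E-E'|\le60e^{-P}.
\end{equation}
Indeed, the $m_1$-resonant sites for $(x,E)$ in $\Lambda_{7m}$ lie in an interval $I$ of length $5m_1+1$. Both minimizing vectors satisfy $\|(H-E)\phi\|\le2\delta$. By \eqref{eq:contract}, both are at most $2e^{-m_1/2}$ at each site outside $I$. Since $\delta<e^{-CS|I|}$, Lemma~\ref{lem:Wronskian} gives \eqref{eq:unique}.

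For an interval $U\subset\R$ of length $\delta$, let $X_U$ be the set of $x\in[0,1]^d$ such that
\begin{enumerate}
\item[(i)] $\tilde s(x,E),\ \tilde s(x+t',E)\le2e^{-P}$ for some $E\in U$;
\item[(ii)] the set $\{E\in U:\tilde s(x,E)\le2e^{-P}\}$ has diameter at most $60e^{-P}$.
\end{enumerate}
By (S1), $X_U$ has degree at most $m^C$. By \eqref{eq:unique}, $C\lambda/\delta$ such sets cover $\cR_{7m}(t',P)\setminus\cE$. Suppose that \eqref{eq:weak} fails. Then some $X_U$ has measure at least $\delta^2$. By (S3) it contains a ball $B(x_0,3r)$ with $r=\delta^3$.

Let $k_0=\lfloor r/\|t'\|\rfloor\le\exp(m^\alpha)$ and $u=k_0t'$, so that $r/2\le\|u\|\le r$. For $x\in B(x_0,r)$ the points $x+it'$, $0\le i\le k_0$, lie in $X_U$. Let $E^{(i)}$ be an energy given by (i) at $x+it'$. Property (ii) at $x+(i+1)t'$ gives $|E^{(i)}-E^{(i+1)}|\le60e^{-P}$ for $i<k_0$. Hence
\[
s(x,E^{(0)}),\ s(x+u,E^{(0)})\le(60k_0+3)e^{-P}<e^{-P/2}.
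\]
Thus $B(x_0,r)\subset\cR_{7m}(u,P/2)$. By \eqref{eq:DC}, $\|u-k\omega\|\ge r/2\ge\exp(-m_2^\alpha)$ for all $|k|\le15m$. So \eqref{eq:far} applies to $u$ with $n=7m$. This is a contradiction, because the ball has measure $c\exp(-3dm_1^2)$.
\end{proof}

This completes the proof of Theorem~\ref{thm:fixed}.

\section{Finite and Infinite Volume: Proofs of Theorems A, B, C}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $\ell=\lfloor R^{1/(C_1+2)}\rfloor$ and $\Omega(R)=\bigcup_{\ell'\ge\ell}\Omega_{\ell'}$, with $\Omega_{\ell'}$ from Proposition~\ref{prop:remove}. Fix $C_1=C_1(d)$ so that $\mes\Omega(R)\le R^{-1/2}$. Fix $C_0$ so that $R\ge(\log N)^{C_0}$ implies $N\le\exp(\ell^{c_1})$.

Write $J_n=\Lambda_\ell(n)\cap[1,N]$. By Proposition~\ref{prop:remove}, the following holds for $x$ outside a set of measure $N^2\exp(-3\ell^{c_1})\le\exp(-\ell^{c_1})$. For every admissible $E$, any two sites $n\in[1,N]$ with $s^0_{J_n}(x,E)<\exp(-\ell^\sigma)$ are less than $\ell^{C_1}$ apart. So these sites lie in an interval of length at most $R/\ell$, and Proposition~\ref{prop:cond} gives the theorem.
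\end{proof}

In Theorems~\ref{thm:B} and \ref{thm:C} we may assume that $V$ has no non-zero period. To see this, let the rows of an integer matrix $M$ be a basis of the lattice generated by the Fourier support of $V$, and let $d'\ge1$ be its rank. Then $V(x)=V'(Mx)$, where $V'$ is analytic on $\T^{d'}$ and has no non-zero period. The map $x\mapsto Mx$ carries Haar measure to Haar measure, and $M\omega\in\T^{d'}(a',b)$ with $a'=a'(V,a,b)$.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\ell=\lfloor R^{1/4}\rfloor$ and $\ell_1=\lfloor\ell^\sigma/3\rfloor$. For suitable $C_0$ both are large and $N\le\exp(\ell_1^{\beta/2})$. Remove the sets of Remark~\ref{rem:cluster} for $\Lambda=[1,N]$ and these two scales. Their total measure is at most $\exp(-R^{c_0})$.

Let $\Sigma$ be the union of the spectra of $H_{\Lambda_\ell(n)\cap[1,N]}(x)$ over the $2\ell$ sites $n\in[1,N]$ with $\Lambda_\ell(n)\not\subset[1,N]$. Then $\#\Sigma\le4\ell^2$. If $\dist(E_j,\Sigma)\ge\exp(-\ell^\sigma)$, then Proposition~\ref{prop:cond} applies with $|I|=5\ell+1$, and gives \eqref{eq:loc} and \eqref{eq:sep}.

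It remains to count the other eigenvalues. Fix $E\in\Sigma$ and suppose $|E_j-E|<\exp(-\ell^\sigma)\le e^{-3\ell_1}$. Apply \eqref{eq:contract} at the scale $\ell_1$ and the energy $E$. It gives $|\psi_j(n)|\le2e^{-\ell_1/2}$, unless $n$ is $\ell_1$-resonant for $(x,E)$ or $\Lambda_{\ell_1}(n)\not\subset[1,N]$. There are at most $8\ell_1$ such sites, and they carry at least half of the mass of $\psi_j$. By orthogonality there are at most $16\ell_1$ such indices $j$. The total is at most $64\ell^2\ell_1\le R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
By the Borel--Cantelli lemma, for almost every $x$ the conclusion of Remark~\ref{rem:cluster} holds with $\Lambda=[-m^3,m^3]$ for all $m\ge m_0(x)$. Fix such an $x$. Let $E\in\spec H(x)$, and let $\psi\ne0$ be a polynomially bounded solution of $H(x)\psi=E\psi$. Choose $n_0\in\{0,1\}$ with $\psi(n_0)\ne0$. By \eqref{eq:contract}, $n_0$ is $m$-resonant for all sufficiently big $m$. So no site $k$ with $5m+1<|k|\le m^3$ is $m$-resonant.

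Given $n$ with $|n|$ big, take $m=\lfloor|n|^{1/2}\rfloor$. Starting from $n$, we can iterate \eqref{eq:contract} at least $(|n|-5m-1)/(m+1)$ times within $[-3|n|,3|n|]$. This gives $|\psi(n)|\le\exp(-(L(E)-o(1))|n|)$. Spectrally almost every energy has a polynomially bounded solution, so the first assertion follows.

For the second, let $m=\lfloor|n|/6\rfloor$ be large, and let $(\psi_j)$ now be an orthonormal eigenbasis of $H(x)$. The shift $n\omega$ is $m$-separated. So outside a set of $x$ of measure $\exp(-m^\beta)$, no energy makes both $0$ and $n$ $m$-resonant. For these $x$, \eqref{eq:contract} gives
\[
|\psi_j(0)\psi_j(n)|\le\kappa\sum_{|k|\le m+1}\big(|\psi_j(k)\psi_j(n)|+|\psi_j(0)\psi_j(n+k)|\big),\qquad\kappa=e^{-m/2}.
\]
Sum over $j$ and use the Cauchy--Schwarz inequality. We obtain
\[
\sup_{s\in\R}|\langle\delta_n,e^{-isH(x)}\delta_0\rangle|\le(4m+6)e^{-m/2}.
\]
On the exceptional set the left side is at most $1$, and the theorem follows.
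\end{proof}

\end{document}
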